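\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\cG{\mathcal G}
\def\cC{\mathcal C}
\def\cK{\mathcal K}
\def\MO{\operatorname{MO}}

\title[Supercritical Moser--Trudinger growth and waves]{Supercritical Moser--Trudinger growth and global regularity for wave equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35L71, 35B65, 35B33, 46E35}
\keywords{Moser--Trudinger inequality; supercritical growth; defocusing wave equation; global regularity; scattering}

\begin{document}

\begin{abstract}
We prove that the defocusing wave equation
\[
u_{tt}-\Delta u+f(u)=0
\]
in two space dimensions has a global smooth solution for all smooth real data, however fast $f$ grows. We ask only that $f$ be odd and that $f/(1+F)$ be monotone near infinity, where $F$ is the primitive of $f$. The data need not be small or symmetric. Thus the Moser--Trudinger growth $e^{u^2}$, which was reached by Struwe, is not a threshold for regularity. A second theorem covers variable exponents such as $e^{|u|^{p(x)}}$. As an application we obtain uniform bounds and scattering for large data. The proofs rest on a substitute for the maximum principle.
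\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be the unit disc in $\R^2$. By the theorems of Trudinger \cite{Tr} and Moser \cite{Mos},
\begin{equation}\label{eq:MT}
\sup_{u\in H^1_0(B):\ \int_B|\nabla u|^2dx\le1}\ \int_B\exp(4\pi u^2)\,dx<+\infty,
\end{equation}
and neither the constant $4\pi$ nor the exponent $2$ can be raised. For this reason $e^{u^2}$ is regarded as the critical growth in the plane, and any faster growth is called supercritical.

Building on \cite{dORU}, Ng\^o and Nguyen \cite{NN} showed that for radial functions the exponent $2$ in \eqref{eq:MT} can be replaced by $2+|x|^\alpha$. They used this to solve a Dirichlet problem with the corresponding growth. The gain is possible because radial functions concentrate only at the origin, where the exponent keeps its classical value. One would like to know what can be done when the growth is supercritical everywhere and there is no symmetry. For focusing elliptic problems such growth creates new kinds of blow-up; see \cite{Nai,dPGM}. For defocusing elliptic problems the maximum principle makes the growth irrelevant.

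In this paper we answer the question for the defocusing wave equation, which has no maximum principle. We consider real solutions of
\begin{equation}\label{eq:NLW}
\left\{
\begin{aligned}
u_{tt}-\Delta u+f(u)&=0&&\text{in }\R\times\R^2,\\
(u,u_t)|_{t=0}&=(u_0,u_1).
\end{aligned}
\right.
\end{equation}
With $F(\xi)=\int_0^\xi f$, the conserved energy is
\[
E=\int_{\R^2}\Big(\frac12u_t^2+\frac12|\nabla u|^2+F(u)\Big)dx .
\]

The large data theory of \eqref{eq:NLW} has so far followed \eqref{eq:MT}. After the small data results of Nakamura and Ozawa \cite{NO}, Ibrahim, Majdoub and Masmoudi \cite{IMM1} solved the problem with $f(u)=ue^{4\pi u^2}$ up to the energy level dictated by Moser's constant. Scattering in that range was studied in \cite{IMMN}. Above that level the problem is ill-posed in the energy space in a suitable sense \cite{IMM2}. Struwe nevertheless proved that smooth solutions with this nonlinearity are global at every energy, first for radial data \cite{S11} and then in general \cite{S13}. Sack and Struwe \cite{SaS} proved a corresponding scattering theorem. We know of no global regularity theorem for arbitrary large data when $f$ grows like $e^{|u|^p}$ with $p>2$, even in the radial case.

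For comparison, in three dimensions regularity holds up to the critical power \cite{J,S88,G}, and there are results slightly beyond it \cite{T07,CH}. Blow-up does occur for supercritical defocusing systems \cite{T16}, and for complex solutions in dimensions four and higher \cite{SWZ}.

We use the following conditions on the nonlinearity:
\begin{enumerate}
\item[($F_1$)] $f$ is smooth and $\xi f(\xi)\ge0$ for all $\xi\in\R$;
\item[($F_2$)] $f$ is odd and $f/(1+F)$ is monotone for large $\xi$.
\end{enumerate}
Our main result is the following.

\begin{theorem}\label{thmMain}
Assume $(F_1)$ and $(F_2)$. Then for all $u_0,u_1\in C^\infty(\R^2)$ the problem \eqref{eq:NLW} has a unique solution $u\in C^\infty(\R\times\R^2)$.
\end{theorem}

Condition $(F_2)$ places no limit on the growth. It holds for $f=G'e^G$, where $G$ is any smooth even convex function with $G(0)=0$. It also holds for $\xi e^{\xi^4}$, for $\sinh(\sinh\xi)$ and for the higher iterates of $\sinh$, since these functions and their primitives belong to a Hardy field.

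For growth like $e^{|\xi|^p}$ we need neither oddness nor monotonicity, and $f$ may depend on $x$.

\begin{theorem}\label{thmVariable}
Let $f=f(x,\xi)$ be smooth with $\xi f(x,\xi)\ge0$, and put $F(x,\xi)=\int_0^\xi f(x,\cdot)$. Assume that
\begin{enumerate}
\item[($F_3$)] on each bounded set of $x$ there are $C,k\ge1$ such that
\[
|f(x,\xi)|\le C(1+|\xi|)^k\big(1+F(x,\xi)\big)\qquad\text{for all }\xi\in\R .
\]
\end{enumerate}
Then the conclusion of Theorem \ref{thmMain} holds for $u_{tt}-\Delta u+f(x,u)=0$.
\end{theorem}

An example is $F(x,\xi)=\exp\big((1+\xi^2)^{p(x)/2}\big)-e$ with any smooth positive exponent $p(x)$. In contrast with \cite{NN}, the exponent need not be critical at any point.

As an application we describe the long time behavior. This extends the theorem of \cite{SaS} to arbitrary growth.

\begin{theorem}\label{thmScattering}
Assume $(F_1)$, $(F_2)$ and
\begin{enumerate}
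\item[($F_4$)] there are $C>0$ and $\theta\in(3/4,1)$ such that $|f|\le CF^\theta$ wherever $F\le1$.
\end{enumerate}
Let $u_0,u_1\in C_c^\infty(\R^2)$. Then $u$ is bounded on $\R\times\R^2$. If in addition $\xi f(\xi)\ge6F(\xi)$ for all $\xi$, then there are free waves $u_\pm$ of finite energy such that
\[
\|\nabla_{t,x}(u-u_\pm)(t)\|_{L^2(\R^2)}\to0\qquad\text{as }t\to\pm\infty .
\]
\end{theorem}

For instance, the whole theorem applies to $f(\xi)=\xi^5e^{\xi^{2k}}$ for every integer $k\ge1$.

Here is the idea of the proofs. Let $\sigma$ bound $|f|/(1+F)$ on the range of $u$. For $f\sim e^{|\xi|^p}$ this is only a power of $\sup|u|$. The flux of energy through light cones shows that the free wave issued from $u$ at a given time is, after a time $\rho$, almost constant at the scale $\rho/\sigma^2$. Hence it stays within $O(\sqrt{\log\sigma})$ of a mean value of $u$.

Since the fundamental solution is positive, $u$ can rise far above its mean values only if it is very negative at an earlier point nearby. At that point $u$ lies far below its mean values at a smaller scale. The argument can then be repeated forever, which is absurd. The outcome is the estimate
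\begin{equation}\label{eq:log}
\sup|u|^2\le C\log\sigma ,
\end{equation}
which suffices for growth up to $\exp(\exp|\xi|^q)$ with $q<2$. For faster growth we find a long range of scales in which little energy leaves the cone. There the error $\sqrt{\log\sigma}$ improves to a constant, and this forces the nonlinearity to become negligible before the vertex is reached.

Several of our tools are known. The use of a positive fundamental solution together with the flux goes back to \cite{J,S88,G}. Lemma \ref{lemMean} is of Brezis--Gallou\"et type \cite{BG}, and Lemma \ref{lemConformal} is the conformal identity of Morawetz \cite{Mor}. The idea that a small flux makes the angular derivative small, and that this improves the Moser--Trudinger inequality, is due to Struwe \cite{S13}; Lemma \ref{lemBMO} is a variant of it. Ranges of scales with small flux are used for wave maps in \cite{ST}. The new steps are the descent in Lemma \ref{lemMax} and the one-sided argument in Section \ref{subsecEnd}. Our method is limited to real scalar solutions, and we do not know whether $(F_2)$ can be dropped altogether.

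The remaining sections are listed below.

\tableofcontents

\section{Estimates for the far field}\label{secFar}

In this section $f$ may depend on $x$, and we assume only that it is smooth with $\xi f\ge0$. In particular $F\ge0$. We often omit the variable $x$ in $f$ and $F$.

\subsection{Preliminaries}

We recall some standard facts; see \cite{ShS}. Data in $C^\infty_c$ have a unique maximal smooth solution. It propagates with speed at most one, and it is unbounded if its existence time is finite. By cutting off the data and reversing time, we therefore only have to bound $u$ on $[0,T)\times\R^2$ when the data have compact support and $T$ is finite and at most the existence time. Suprema in $x$ are taken over a fixed ball containing the support of $u$.

Fix $0<t_1<\min\{1,T\}$ and let $M>\sup_{[0,t_1]\times\R^2}|u|$. Suppose that $|u|$ reaches the value $M$, for the first time at $(t_0,x_0)$. We move $x_0$ to the origin and use the \emph{reversed time} $s=t_0-t$. The equation keeps its form, the data are given at $s=t_0>t_1$, and
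\begin{equation}\label{eq:M}
|u|\le M\quad\text{for }0\le s\le t_0,\qquad |u(0,0)|=M .
\end{equation}
Let $\sigma\ge e$ be any number such that
\[
|f(\xi)|\le\sigma\big(1+F(\xi)\big)\qquad\text{for }|\xi|\le M .
\]
Constants $C,C_0,C_1,\dots$ may depend on $f$, the data and $T$, but never on $M$, $\sigma$ or $t_0$. We shall show that suitable large values of $M$ are not reached, which bounds $u$.

For $p=(s,x)$ and $0<\rho\le\min\{1,t_0-s\}$ we call
\[
K(p,\rho)=\{(s',y):|y-x|\le s'-s\le\rho\}
\]
a \emph{cone}. We write $(w)_D$ for the mean of $w$ over $D$, and
\[
\bar u(p,\rho)=\big(u(s+\rho,\cdot)\big)_{B_\rho(x)}
\]
for the mean of $u$ over the base of the cone. The local energy identity gives the flux bound
\begin{equation}\label{eq:flux}
\int_{|y-x|<t_0-s}\Big(\frac12|\nabla\phi|^2+F(\phi)\Big)dy\le E,\qquad\text{where }\phi(y)=u(s+|y-x|,y).
\end{equation}

For $0\le a\le t_0$ let $v_a$ be the free wave with the same Cauchy data as $u$ at $s=a$. For $p=(s,x)$ and $q=(s',y)$ put
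\[
\cG(p,q)=\frac1{2\pi}\big((s'-s)^2-|y-x|^2\big)^{-1/2}\qquad\text{if }|y-x|<s'-s,
\]
and $\cG(p,q)=0$ otherwise. Duhamel's formula reads
\begin{equation}\label{eq:Duhamel}
v_a(p)=v_b(p)-\int_{a<s'<b}\cG(p,q)f(u(q))\,dq\qquad\text{for }s\le a\le b\le t_0 .
\end{equation}
Note that $v_s(p)=u(p)$ and that $\int_{K(p,\rho)}\cG(p,q)\,dq=\rho^2/2$.

If $w$ is $u$ or one of the $v_a$, then $\int(w_s^2+|\nabla w|^2)dx\le2E$ at every time. By the inequalities of Poincar\'e and Cauchy--Schwarz,
\begin{equation}\label{eq:near}
\big|(w(s))_D-(w(s'))_{D'}\big|\le C_0
\end{equation}
whenever $D,D'$ are discs with radii in $[\rho/2,\rho]$, their centers are at most $2\rho$ apart, and $|s-s'|\le2\rho$. The radial estimate behind \eqref{eq:MT}, applied to circular means, gives
\begin{equation}\label{eq:radial}
\big|(w(s))_{B_\ell(x)}-(w(s))_{B_\rho(x)}\big|\le C\sqrt{1+\log(\rho/\ell)}\qquad\text{for }0<\ell\le\rho .
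\end{equation}

\subsection{The free waves issued from the solution}

\begin{lemma}\label{lemHolder}
Let $0<\rho\le1$ and $a\le t_0$. If the times of $p$ and $p'$ lie in $[0,a-\rho]$ and $|p-p'|\le4\rho$, then
\[
|v_a(p)-v_a(p')|\le C\sigma\Big(\frac{|p-p'|}{\rho}\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We use \eqref{eq:Duhamel} with $b=t_0$. The function $v_{t_0}$ is the free wave with the original data, so its Lipschitz constant is at most $C$. It remains to estimate the integral.

Put $\delta=|p-p'|$ and $p=(s,x)$. For $q=(s',y)$ with $s'>a$ let $\tau=s'-s\ge\rho$ and $\eta=\tau-|y-x|$. Define $\tau',\eta'$ in the same way from $p'$, so that $|\eta-\eta'|\le2\delta$. Where $\eta>0$ we have
\[
\cG\le C(\tau\eta)^{-1/2},\qquad|\nabla_p\cG|\le C\tau^{-1/2}\eta^{-3/2}.
\]
Using the mean value theorem when $\eta\ge4\delta$, we get
\begin{equation}\label{eq:kernel}
|\cG(p,q)-\cG(p',q)|\le C\,\frac{\mathbf 1_{\{0<\eta<6\delta\}}}{\sqrt{\tau\eta}}
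+C\,\frac{\mathbf 1_{\{0<\eta'<6\delta\}}}{\sqrt{\tau'\eta'}}
+C\,\frac{\delta\,\mathbf 1_{\{\eta\ge4\delta\}}}{\sqrt\tau\,\eta^{3/2}} .
\end{equation}
In the variables $(\eta,y)$ we have $dq=d\eta\,dy$, and the level sets of $\eta$ are light cones with vertices $(s+\eta,x)$. Hence \eqref{eq:flux} gives, for each fixed $\eta>0$,
\begin{equation}\label{eq:weighted}
\int_{a<s'<t_0}\tau^{-1/2}|f(u)|\,dy\le\sigma\rho^{-1/2}(E+\pi T^2)\le C\sigma\rho^{-1/2}.
\end{equation}
The same holds for $\tau',\eta'$. Now multiply \eqref{eq:kernel} by $|f(u)|$, and integrate first in $y$ and then in $\eta$ or $\eta'$. The result is at most $C\sigma\rho^{-1/2}\delta^{1/2}$.
\end{proof}

\begin{lemma}\label{lemMean}
For every cone $K(p,\rho)$ with $p=(s,x)$ we have
\[
|v_{s+\rho}(p)-\bar u(p,\rho)|\le C\sqrt{\log\sigma}.
\]
\end{lemma}

\begin{proof}
Put $v=v_{s+\rho}$ and $\ell=\rho/\sigma^2$. By Lemma \ref{lemHolder}, $v(p)$ is within $C$ of $(v(s))_{B_\ell(x)}$. By \eqref{eq:radial}, this mean is within $C\sqrt{\log\sigma}$ of $(v(s))_{B_\rho(x)}$. By \eqref{eq:near}, the latter is within $C_0$ of $(v(s+\rho))_{B_\rho(x)}=\bar u(p,\rho)$.
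\end{proof}

\section{A substitute for the maximum principle: Proof of Theorem \ref{thmVariable}}\label{secMax}

We keep the setting of Section \ref{secFar}. The next lemma is the heart of the paper.

\begin{lemma}\label{lemMax}
Let $h\ge\max\{1,C_0\}$, and let $K(p,\rho)$ be a cone with the following properties:
\begin{enumerate}
\item[(a)] $\rho^2|f(x,\xi)|\le1$ for $|\xi|\le4h$;
\item[(b)] $|v_{s+r}(q)-\bar u(q,r)|\le h$ for every cone $K(q,r)\subset K(p,\rho)$, where $s$ is the time of $q$.
\end{enumerate}
Then, for each choice of sign,
\[
\pm u(p)\le\max\{\pm\bar u(p,\rho),h\}+3h .
\]
\end{lemma}

\begin{proof}
Call a cone $K(q,r)\subset K(p,\rho)$ \emph{bad} if
\[
\pm u(q)>\max\{\pm\bar u(q,r),h\}+3h
\]
for one of the two signs. We claim that every bad cone contains a bad cone of at most half its height.

Let $K(q,r)$ be bad with the sign $+$; the other case is symmetric. Let $s$ be the time of $q$, and put
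\[
\ell=\max\{\bar u(q,r),h\}+2h\ge3h .
\]
By (b) and \eqref{eq:near},
\[
v_{s+r/2}(q)\le\bar u(q,r/2)+h\le\bar u(q,r)+2h\le\ell ,
\]
whereas $v_s(q)=u(q)>\ell+h$. Since $v_a(q)$ is continuous in $a$, there is a smallest $r_1\in(0,r/2]$ with $v_{s+r_1}(q)=\ell$.

Suppose that $u\ge-4h$ in $K(q,r_1)$. Since $\cG\ge0$, and $f(\xi)\ge0$ for $\xi\ge0$, formula \eqref{eq:Duhamel} and (a) would give $u(q)-v_{s+r_1}(q)\le1/2$. This is false. Hence there is $q'\in K(q,r_1)$ with $u(q')<-4h$. Its time is $s+r'$ with $0<r'\le r_1$.

By the minimality of $r_1$ we have $v_{s+r'}(q)\ge\ell\ge3h$. Then (b) gives $\bar u(q,r')\ge2h$, and \eqref{eq:near} gives $\bar u(q',r')\ge h$. Therefore
\[
-u(q')>4h=\max\{-\bar u(q',r'),h\}+3h .
\]
Moreover $K(q',r')\subset K(q,2r')\subset K(q,r)$. So $K(q',r')$ is bad, and the claim follows.

If $K(p,\rho)$ were bad, we would obtain bad cones $K(q_j,r_j)\subset K(p,\rho)$ with $r_j\to0$. Each of them satisfies $|u(q_j)-\bar u(q_j,r_j)|>3h$. This contradicts the uniform continuity of $u$ on $K(p,\rho)$.
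\end{proof}

By Lemma \ref{lemMean}, hypothesis (b) always holds with $h=C\sqrt{\log\sigma}$.

\begin{proof}[Proof of Theorem \ref{thmVariable}]
By $(F_3)$ we may take $\sigma=C(1+M)^k$, and so $h=C\sqrt{\log M}$ for large $M$. Integrating $(F_3)$ gives $\log(1+F)\le C(1+|\xi|)^{k+1}$. Hence (a) holds with $\rho=t_1\exp(-Ch^{k+1})$. Since $T$ is finite, the energy bound gives $\|u(s)\|_{L^2}\le C$. Then \eqref{eq:radial} yields $|\bar u(0,\rho)|\le Ch^{(k+1)/2}$. Lemma \ref{lemMax} at the origin now shows that
\[
M\le C(\log M)^{(k+1)/4}.
\]
Thus large values of $M$ are not reached.
\end{proof}

From now on $f$ is odd and independent of $x$. We may assume $f\not\equiv0$. We next prove \eqref{eq:log}.

\begin{proposition}\label{propLog}
If $f$ is odd and satisfies $(F_1)$, then \eqref{eq:M} implies $M\le C\sqrt{\log\sigma}$.
\end{proposition}

\begin{proof}
Fix $\xi_0>0$ with $F(\xi_0)>0$. Take $h=C\sqrt{\log\sigma}\ge\max\{1,C_0,\xi_0\}$ such that (b) holds, and put $W=4h$. We may assume $W\le M$. Since $F$ is nondecreasing on $[0,+\infty)$, condition (a) holds with
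\[
\rho=\min\big\{t_1,\ \big(\sigma(1+F(W))\big)^{-1/2}\big\}.
\]
Define $\rho'>0$ by $\rho'^2=(E+1)/F(W)$. Then $\rho\le\rho'\le C\sqrt\sigma\,\rho$. At each time the set $\{|u|\ge W\}$ has area at most $E/F(W)$, which is less than half the area of $B_{\rho'}$. By Poincar\'e's inequality, $|(u(\rho))_{B_{\rho'}}|\le W+C$. By \eqref{eq:radial}, $|\bar u(0,\rho)|\le W+C\sqrt{\log\sigma}$. Lemma \ref{lemMax} at the origin completes the proof.
\end{proof}

Put
\[
G=\log(1+F),\qquad\sigma(M)=e+\max_{[0,M]}G' .
\]
Proposition \ref{propLog} shows that $u$ is bounded whenever
\begin{equation}\label{eq:moderate}
\liminf_{M\to+\infty}M^{-2}\log\sigma(M)=0 .
\end{equation}
No monotonicity is needed for this.

\section{Arbitrary growth: Proof of Theorem \ref{thmMain}}\label{secMain}

\subsection{Three lemmas}

For a function $w(s,x)$ we write
\[
Sw=sw_s+x\cdot\nabla w,\qquad Lw=s\nabla w+xw_s,\qquad\Omega w=x_1\partial_2w-x_2\partial_1w,
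\]
and we define the conformal energy
\[
\cC[w](s)=\frac12\int_{B_s}\big((Sw+w)^2+|Lw|^2+(\Omega w)^2\big)dx .
\]

\begin{lemma}\label{lemConformal}
Let $u$ be a smooth solution of $u_{ss}-\Delta u+f(u)=0$, let $c\in\R$, and put $\phi(y)=u(|y|,y)$. Then
\begin{multline*}
\frac d{ds}\Big(\cC[u-c](s)+\int_{B_s}(s^2+|x|^2)F(u)\,dx\Big)\\
=\frac12\int_{\partial B_s}(2y\cdot\nabla\phi+\phi-c)^2+s\int_{B_s}\big(6F(u)-(u-c)f(u)\big)dx .
\end{multline*}
\end{lemma}

\begin{proof}
Put $w=u-c$, $\psi=\phi-c$ and $Z=(s^2+|x|^2)\partial_s+2s\,x\cdot\nabla$. Direct differentiation gives
\[
(Zw+sw)(w_{ss}-\Delta w)=\partial_sQ-\operatorname{div}P,
\]
where
\begin{align*}
Q&=\tfrac12\big((Sw+w)^2+|Lw|^2+(\Omega w)^2\big)-\tfrac12\operatorname{div}(xw^2),\\
P&=(Zw+sw)\nabla w+s\,x\,(w_s^2-|\nabla w|^2).
\end{align*}
On $|x|=s=r$ we have $Q+P\cdot x/r=2r^2\psi_r^2+r\psi\psi_r-\psi^2/2$. Also $\cC[w]=\int_{B_s}Q+\frac s2\int_{\partial B_s}\psi^2$, and the derivative of the last term is $\int_{\partial B_s}(\psi^2+r\psi\psi_r)$. Hence
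\[
\frac d{ds}\cC[w]=\frac12\int_{\partial B_s}(2r\psi_r+\psi)^2-\int_{B_s}\big(Z(F(u))+s\,wf(u)\big)dx .
\]
The field $Z$ is tangent to the cone $|x|=s$, and its space-time divergence is $6s$. An integration by parts gives the result.
\end{proof}

In particular, $\cC[w]$ is nondecreasing in $s$ if $w$ is a free wave. We also note that $\partial_s[s\,w(s,s\zeta)]=(Sw+w)(s,s\zeta)$ for any smooth $w$. Taking $L^2$ norms over $|\zeta|<1$ gives
\begin{equation}\label{eq:L2}
\Big|\,\|w(s)\|_{L^2(B_s)}-\|w(s')\|_{L^2(B_{s'})}\Big|\le\int_{s'}^s\sqrt{2\,\cC[w](r)}\ \frac{dr}r\qquad\text{for }0<s'<s .
\end{equation}

For a disc $D$ let $\MO(g,D)=(|g-(g)_D|)_D$ be the mean oscillation of $g$.

\begin{lemma}\label{lemBMO}
Let $0<\varepsilon\le1$, and let $g\in H^1(B_1)$ satisfy
\[
\|\nabla g\|_{L^2(B_1)}\le1,\qquad\|g\|_{L^2(B_1)}+\|\Omega g\|_{L^2(B_1)}+\|\nabla g\|_{L^2(B_{1/2})}\le\varepsilon .
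\]
Then $\MO(g,D)\le C\varepsilon^{1/3}$ for every disc $D\subset B_1$.
\end{lemma}

\begin{proof}
Let $\ell$ be the radius of $D$, and put $k=\lceil\varepsilon^{-2/3}\rceil$. If $\ell\ge1/(100k)$, then $\MO(g,D)\le C\varepsilon/\ell\le Ck\varepsilon$. If $D\subset B_{1/2}$, Poincar\'e's inequality gives $\MO(g,D)\le C\varepsilon$.

In the remaining case the center of $D$ is at distance at least $1/4$ from the origin. The rotations of $D$ about the origin by the angles $16j\ell$, $0\le j<k$, are then disjoint. One of them, say $D'$, satisfies $\int_{D'}|\nabla g|^2\le1/k$, so $\MO(g,D')\le Ck^{-1/2}$. If $\mathcal R$ is the rotation taking $D$ to $D'$, then $\|g\circ\mathcal R-g\|_{L^2(B_1)}\le16k\ell\,\varepsilon$. Hence $\MO(g,D)\le Ck^{-1/2}+Ck\varepsilon$.
\end{proof}

\begin{lemma}\label{lemKernel}
Let $p=(s,x)$ and $r>0$. For every $q=(s',y)$ with $s'>s+r$,
\[
\frac1{\pi r^2}\int_{B_r(x)}\cG\big((s+r,x'),q\big)\,dx'\le C\,\cG(p,q).
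\]
\end{lemma}

\begin{proof}
Put $\tau=s'-s$ and $\eta=\tau-|y-x|$. If $\eta\le0$, both sides vanish. Let $\eta>0$, so that $\cG(p,q)\ge(2\pi)^{-1}(2\tau\eta)^{-1/2}$.

If $\tau\le3r$, the integral is at most $\tau-r\le2r$, while $\cG(p,q)\ge1/(6\pi r)$.

If $\tau>3r$, we use polar coordinates about $y$. Each circle centered at $y$ meets $B_r(x)$ in an arc of length at most $2\pi r$. On $B_r(x)$ the quantity $\mu=\tau-r-|y-x'|$ lies between $\eta-2r$ and $\eta$. So the integral is at most
\[
\frac{Cr}{\sqrt\tau}\int_{(\eta-2r)_+}^\eta\frac{d\mu}{\sqrt\mu}\le\frac{Cr^2}{\sqrt{\tau\eta}} .\qedhere
\]
\end{proof}

\subsection{The choice of the level and of the scales}

We now assume $(F_1)$ and $(F_2)$. We may suppose that \eqref{eq:moderate} fails. Then $G'$ is unbounded, so it is nondecreasing on some interval $[\xi_*,+\infty)$. Moreover there is $\kappa>0$ with $G'(\xi)\ge e^{\kappa\xi^2}$ for large $\xi$.

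There are arbitrarily large $M$ with $G'(M)\le G(M)^2$. Indeed, otherwise $(-1/G)'>1$ near infinity, which is impossible. We take such an $M$, assume \eqref{eq:M}, and derive a contradiction when $M$ is large enough. All inequalities below are meant for such large $M$. Put
\[
J=G(M),\qquad\sigma=J^2,\qquad\cK=\{(s,x):|x|\le s\le t_1\}.
\]
This is an admissible choice of $\sigma$. Since $J\ge G'(M-1)$, we have $M\le J^{1/4}$. By convexity,
\begin{equation}\label{eq:slope}
G'(\xi)\ge\frac J{6M}\ge J^{1/2}\qquad\text{whenever }0<\xi\le M\text{ and }G(\xi)\ge J/5 .
\end{equation}

Let $C_1=1+F(\xi_*)+E$. For small $r$ define $\alpha(r)>0$ by
\[
G(\alpha(r))=\log(C_1/r^2).
\]
The function $F(\max\{|\xi|,\xi_*\})$ is convex. So Jensen's inequality shows that, for a function $\psi$ on a planar set $A$,
\begin{equation}\label{eq:Jensen}
|A|\ge r^2\quad\text{and}\quad\int_AF(\psi)\le E\qquad\text{imply}\qquad|(\psi)_A|\le\alpha(r).
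\end{equation}

Let $\phi(y)=u(|y|,y)$ and $N=J^{1/4}$. The region $e^{-J/4}<|y|<e^{-J/8}$ contains $\lfloor J^{3/4}/8\rfloor$ disjoint concentric annuli whose radii have ratio $e^N$. By \eqref{eq:flux}, one of them satisfies
\begin{equation}\label{eq:quiet}
\int_{\mathcal A}|\nabla\phi|^2dy\le CJ^{-3/4},\qquad\mathcal A=\{Re^{-N}<|y|<R\}.
\end{equation}
Let $m$ be the mean of $\phi$ over $\{R/2<|y|<R\}$. Replacing $u$ by $-u$ if necessary, we assume $m\ge0$. By \eqref{eq:Jensen}, $m\le\alpha(R)$. We set
\[
c=\min\{m,\ \alpha(R)-2J^{-1/4}\},\qquad s_*=Re^{-N/3}.
\]
Then $c\ge0$ and $|c-m|\le2J^{-1/4}$. Note also that $J/4\le G(\alpha(R))\le J/2+C$, so $\alpha(R)<M$.

\subsection{A lower bound for the solution}

\begin{lemma}\label{lemSmall}
Let $s_*\le a\le R$ and $a/2\le s\le a$. Then $g=v_a(s,\cdot)-c$ satisfies
\[
s^{-1}\|g\|_{L^2(B_s)}+s^{-1}\|\Omega g\|_{L^2(B_s)}+\|\nabla g\|_{L^2(B_{s/2})}\le CJ^{-1/4}.
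\]
\end{lemma}

\begin{proof}
We first check that
\begin{equation}\label{eq:sign}
6F(\xi)-(\xi-c)f(\xi)\le J^{-1}R^{-2}\qquad\text{for }|\xi|\le M .
\end{equation}
If $G(\xi)\le G(\alpha(R))-J^{1/4}$, the left hand side is at most
\[
(6+2M\sigma)\,e^{G(\xi)}\le CJ^3e^{-J^{1/4}}R^{-2},
\]
which is enough. Otherwise $G(\xi)\ge J/5$. Then \eqref{eq:slope} gives $|\xi|\ge\alpha(R)-J^{-1/4}\ge c+J^{-1/4}$, and therefore
\[
(\xi-c)f(\xi)\ge J^{-1/4}|f(\xi)|\ge J^{1/4}\big(1+F(\xi)\big)\ge6F(\xi).
\]
This proves \eqref{eq:sign}.

Next let $Re^{-N/2}\le s\le R$. By \eqref{eq:quiet} and the Cauchy--Schwarz inequality, any two circular means of $\phi$ in $\mathcal A$ differ by at most $C(NJ^{-3/4})^{1/2}=CJ^{-1/4}$. Hence all of them are within $CJ^{-1/4}$ of $c$. Wirtinger's inequality on circles and \eqref{eq:quiet} now give
\[
\int_{\mathcal A\cap B_s}(2y\cdot\nabla\phi+\phi-c)^2dy\le CJ^{-1/2}s^2 .
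\]
The same integral over $|y|<Re^{-N}$ is at most $C(E+M^2)R^2e^{-2N}\le J^{-1/2}s^2$. Integrating Lemma \ref{lemConformal} from $0$ to $s$ and using \eqref{eq:sign}, we obtain
\[
\cC[u-c](s)\le CJ^{-1/2}s^2\qquad\text{for }Re^{-N/2}\le s\le R .
\]
Now apply \eqref{eq:L2} between $s'=Re^{-N/2}$ and $a$. Since $|u-c|\le2M$,
\[
\|u(a)-c\|_{L^2(B_a)}\le CMRe^{-N/2}+CJ^{-1/4}a\le CJ^{-1/4}a .
\]

Let $w=v_a-c$ and $a/2\le s\le a$. Since $w$ is a free wave,
\[
\cC[w](s)\le\cC[w](a)=\cC[u-c](a)\le CJ^{-1/2}s^2 .
\]
A second use of \eqref{eq:L2} gives $\|w(s)\|_{L^2(B_s)}\le CJ^{-1/4}s$. Thus $w$, $Sw$, $Lw$ and $\Omega w$ all have norm at most $CJ^{-1/4}s$ in $L^2(B_s)$. Finally, the identities
\[
(s^2-|x|^2)w_s=sSw-x\cdot Lw,\qquad s\nabla w=Lw-xw_s
\]
show that $|\nabla w|\le C(|Sw|+|Lw|)/s$ for $|x|\le s/2$.
\end{proof}

\begin{lemma}\label{lemLower}
There is a constant $W$, independent of $M$, such that
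\[
u\ge-W\qquad\text{in }\cK\cap\{s_*\le s\le R/2\}.
\]
\end{lemma}

\begin{proof}
Let $q=(s,x)\in\cK$ and $0<r\le s$, and suppose that $a=s+r\in[s_*,R]$. We claim that
\begin{equation}\label{eq:constant}
|v_a(q)-\bar u(q,r)|\le C .
\end{equation}
Let $D_j$ be the image of $B_s$ under the homothety with center $x$ and ratio $2^{-j}r/s$. These are nested discs of radii $2^{-j}r$. They lie in $B_s$ and contain $x$ in their closures. Write $m_j=(v_a(s))_{D_j}$.

Lemmas \ref{lemSmall} and \ref{lemBMO}, after rescaling, give
\[
|m_{j+1}-m_j|\le4\MO(v_a(s),D_j)\le CJ^{-1/12}.
\]
For $j_1=\lceil2\log_2\sigma\rceil$ it follows that $|m_{j_1}-m_0|\le CJ^{-1/12}\log J\le1$. Lemma \ref{lemHolder} gives $|v_a(q)-m_{j_1}|\le C$, and \eqref{eq:near} gives $|m_0-\bar u(q,r)|\le C_0$. This proves \eqref{eq:constant}.

Now let $p\in\cK$ have time $s\in[s_*,R/2]$. Every cone contained in $K(p,s)$ is of the type just considered. So hypothesis (b) of Lemma \ref{lemMax} holds in $K(p,s)$ with a constant $h$ independent of $M$. Hypothesis (a) holds because $s\le e^{-J/8}$. By Lemma \ref{lemSmall} at the time $a=2s$, we have $\bar u(p,s)\ge c-CJ^{-1/4}\ge-h$. Hence $-u(p)\le4h$.
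\end{proof}

\subsection{An upper bound and the end of the proof}\label{subsecEnd}

Put
\[
\Lambda=\sigma^6,\qquad r_k=\tfrac14R\Lambda^{-k},\qquad k_0=\lceil\log^2J\rceil,\qquad r_*=r_{k_0},\qquad b=\alpha(r_*).
\]
Since $\log(R/r_*)\le C\log^3J$, we have $s_*\le r_*\Lambda^{-2}$. In particular $r_*\ge e^{-J/4}$ and $G(b)\le J/2+C$. As $G'\le\sigma$ on $[0,M]$ and $G(M)=J$, it follows that
\begin{equation}\label{eq:room}
W+2\le b,\qquad b+3/\sigma<M .
\end{equation}
For the same reason,
\begin{equation}\label{eq:fbound}
|f(\xi)|\le\sigma e^{G(b)+3}\le C\sigma r_*^{-2}\qquad\text{for }|\xi|\le b+3/\sigma .
\end{equation}

\begin{lemma}\label{lemUpper}
Let $p\in\cK$ have time $s\le r_*$. Then
\[
v_a(p)\le b+1/\sigma\qquad\text{whenever }\max\{s,s_*\}\le a\le s+r_* .
\]
\end{lemma}

\begin{proof}
Write $f_\pm$ for the positive and negative parts of $f(u)$. Since $s+r_0\le R/2$, Lemma \ref{lemLower} gives
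\begin{equation}\label{eq:negative}
\int_{\max\{s,s_*\}<s'<s+r_0}\cG(p,q)f_-(q)\,dq\le CR^2\le\sigma^{-2}.
\end{equation}
Define
\[
X_k=v_{s+r_k}(p),\qquad I_k=\int_{s+r_{k+1}<s'<s+r_k}\cG(p,q)f_+(q)\,dq .
\]
By \eqref{eq:Duhamel} and \eqref{eq:negative}, for $0\le k<k_0$,
\begin{equation}\label{eq:step1}
X_{k+1}\le X_k-I_k+\sigma^{-2}.
\end{equation}

On the other hand, at each point of the base of $K(p,r_{k+1})$ we can express $u$ in terms of $v_{s+r_k}$ by \eqref{eq:Duhamel}. By Lemma \ref{lemHolder}, on this base $v_{s+r_k}$ differs from $X_k$ by at most $C\sigma\Lambda^{-1/2}=C\sigma^{-2}$. We average over the base, discard $f_-$, and apply Lemma \ref{lemKernel}. With \eqref{eq:Jensen} this yields
\begin{equation}\label{eq:step2}
b\ge\bar u(p,r_{k+1})\ge X_k-C\sigma^{-2}-C_2I_k
\end{equation}
for some constant $C_2>1$.

Eliminating $I_k$ from \eqref{eq:step1} and \eqref{eq:step2}, we find
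\[
X_{k+1}-b\le(1-1/C_2)(X_k-b)+C\sigma^{-2}.
\]
By Lemma \ref{lemMean}, $X_0\le M+C\sqrt{\log\sigma}\le J$. Hence
\[
X_{k_0}-b\le(1-1/C_2)^{k_0}J+C\sigma^{-2}\le\frac1{2\sigma}.
\]
Finally, \eqref{eq:Duhamel} and \eqref{eq:negative} give $v_a(p)\le X_{k_0}+\sigma^{-2}$ for the stated values of $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMain}]
Lemma \ref{lemLower}, and Lemma \ref{lemUpper} with $a=s$, give
\begin{equation}\label{eq:two}
-W\le u\le b+1/\sigma\qquad\text{in }\cK\cap\{s_*\le s\le r_*\}.
\end{equation}
Consider the tip $\cK_*=\cK\cap\{s\le s_*\}$. Lemma \ref{lemUpper} with $a=s_*$ gives $v_{s_*}\le b+1/\sigma$ in $\cK_*$.

To bound $v_{s_*}$ from below, put $a=r_*/\Lambda$, so that $s_*\le a/\Lambda$. By \eqref{eq:Duhamel}, \eqref{eq:fbound} and \eqref{eq:two},
\[
|v_{s_*}-v_a|\le C\sigma r_*^{-2}a^2=C\sigma\Lambda^{-2}\qquad\text{in }\cK_* .
\]
By Lemma \ref{lemHolder}, the oscillation of $v_a$ in $\cK_*$ is at most $C\sigma\Lambda^{-1/2}$. So the oscillation of $v_{s_*}$ in $\cK_*$ is at most $1$. Since $v_{s_*}=u\ge-W$ on the base of $\cK_*$, we conclude that
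\[
-W-1\le v_{s_*}\le b+1/\sigma\qquad\text{in }\cK_* .
\]

Now let $s$ decrease from $s_*$ to $0$. As long as the values of $u$ in $\cK_*$ remain in $[-W-2,\,b+3/\sigma]$, formulas \eqref{eq:Duhamel} and \eqref{eq:fbound} give
\[
|u-v_{s_*}|\le C\sigma r_*^{-2}s_*^2\le C\sigma\Lambda^{-4}<1/\sigma .
\]
Thus these values stay in the interior of that interval. By continuity this persists up to the vertex. In view of \eqref{eq:room} we obtain $|u(0,0)|<M$, which contradicts \eqref{eq:M}.

So the level $M$ is never reached. Hence $u$ is bounded on $[0,T)\times\R^2$, and the theorem follows.
\end{proof}

\section{Application: Proof of Theorem \ref{thmScattering}}

By time reversal it suffices to consider $t\ge0$.

\subsection{The uniform bound}

The free wave with data in $C_c^\infty$ is Lipschitz on all of $\R\times\R^2$. Therefore the proof of Theorem \ref{thmMain}, including Proposition \ref{propLog}, uses the finiteness of $T$ only in \eqref{eq:weighted}. We show that under $(F_4)$ this estimate holds with a constant independent of $T$.

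For $|\xi|\le M$ we have $|f|\le2\sigma F+CF^\theta$. On the domain of integration in \eqref{eq:weighted} we have $\tau\ge\max\{\rho,|y-x|\}$. By \eqref{eq:flux} and H\"older's inequality,
\[
\int\tau^{-1/2}F(u)^\theta dy\le E^\theta\Big(\int_{\R^2}\max\{\rho,|y|\}^{-\frac1{2(1-\theta)}}dy\Big)^{1-\theta}\le C\rho^{-1/2},
\]
because $\theta>3/4$ and $\rho\le1$. The term $2\sigma F$ contributes at most $2\sigma E\rho^{-1/2}$. Hence we may take $T=+\infty$, and $u$ is bounded.

\subsection{Scattering}

Assume now that $\xi f\ge6F$, and let the data be supported in $B_{s_0/2}$. Apply Lemma \ref{lemConformal} with $s=t+s_0$ and $c=0$. The boundary term vanishes and the last term is nonpositive. Hence
\begin{equation}\label{eq:decay}
\int_{\R^2}F(u(t))\,dx\le Ct^{-2}\qquad\text{for }t\ge1 .
\end{equation}

The proof of Lemma \ref{lemHolder} uses only the bound $|u|\le M$. We may therefore apply it with $M=\sup|u|$ and any $t_0=t\ge1$. Together with \eqref{eq:Duhamel} it gives
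\[
|u(t,x)-u(t,x')|\le C\big(|x-x'|/\rho\big)^{1/2}+C\rho^2\qquad\text{for }|x-x'|\le\rho\le1 .
\]
The choice $\rho=|x-x'|^{1/5}$ shows that $u(t)$, and hence $F(u(t))$, is H\"older continuous with exponent $2/5$, uniformly in $t\ge1$.

Let $\mu=\max_xF(u(t,x))$. Then $F(u(t))\ge\mu/2$ on a disc of radius $\mu^{5/2}/C$. So \eqref{eq:decay} gives $\mu\le Ct^{-1/3}$. Since $u$ is bounded, $|f(u)|\le CF(u)^\theta$ everywhere. Therefore
\[
\|f(u(t))\|_{L^2}\le C\mu^{\theta-1/2}\Big(\int_{\R^2}F(u(t))\,dx\Big)^{1/2}\le Ct^{-1-(2\theta-1)/6}.
\]
Thus $f(u)\in L^1(0,+\infty;L^2(\R^2))$. By the energy inequality for the linear wave equation, $u$ approaches a free wave in the energy norm as $t\to+\infty$. \qed

\begin{thebibliography}{IMMN09}

\bibitem[BG80]{BG} H. Brezis and T. Gallou\"et, Nonlinear Schr\"odinger evolution equations, \emph{Nonlinear Anal.} \textbf{4} (1980), 677--681.

\bibitem[CH23]{CH} M. Colombo and S. Haffter, Global regularity for the nonlinear wave equation with slightly supercritical power, \emph{Anal. PDE} \textbf{16} (2023), 613--642.

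\bibitem[dPGM26]{dPGM} M. del Pino, I. Guerra and M. Musso, A supercritical problem in dimension two, arXiv:2609.22413.

\bibitem[dORU16]{dORU} J.M. do \'O, B. Ruf and P. Ubilla, On supercritical Sobolev type inequalities and related elliptic equations, \emph{Calc. Var. Partial Differential Equations} \textbf{55} (2016), Art. 83.

\bibitem[Gri90]{G} M. Grillakis, Regularity and asymptotic behavior of the wave equation with a critical nonlinearity, \emph{Ann. of Math.} \textbf{132} (1990), 485--509.

\bibitem[IMM06]{IMM1} S. Ibrahim, M. Majdoub and N. Masmoudi, Global solutions for a semilinear, two-dimensional Klein--Gordon equation with exponential-type nonlinearity, \emph{Comm. Pure Appl. Math.} \textbf{59} (2006), 1639--1658.

\bibitem[IMM11]{IMM2} S. Ibrahim, M. Majdoub and N. Masmoudi, Well- and ill-posedness issues for energy supercritical waves, \emph{Anal. PDE} \textbf{4} (2011), 341--367.

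\bibitem[IMMN09]{IMMN} S. Ibrahim, M. Majdoub, N. Masmoudi and K. Nakanishi, Scattering for the two-dimensional energy-critical wave equation, \emph{Duke Math. J.} \textbf{150} (2009), 287--329.

\bibitem[J\"or61]{J} K. J\"orgens, Das Anfangswertproblem im Gro\ss en f\"ur eine Klasse nichtlinearer Wellengleichungen, \emph{Math. Z.} \textbf{77} (1961), 295--308.

\bibitem[Mor62]{Mor} C.S. Morawetz, The limiting amplitude principle, \emph{Comm. Pure Appl. Math.} \textbf{15} (1962), 349--361.

\bibitem[Mos71]{Mos} J. Moser, A sharp form of an inequality by N. Trudinger, \emph{Indiana Univ. Math. J.} \textbf{20} (1971), 1077--1092.

\bibitem[Nai24]{Nai} D. Naimen, Concentration and oscillation analysis of positive solutions to semilinear elliptic equations with exponential growth in a disc, arXiv:2404.01634.

\bibitem[NO99]{NO} M. Nakamura and T. Ozawa, Global solutions in the critical Sobolev space for the wave equations with nonlinearity of exponential growth, \emph{Math. Z.} \textbf{231} (1999), 479--487.

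\bibitem[NN19]{NN} Q.A. Ng\^o and V.H. Nguyen, Supercritical Moser--Trudinger inequalities and related elliptic problems, arXiv:1905.01877.

\bibitem[SS16]{SaS} M. Sack and M. Struwe, Scattering for a critical nonlinear wave equation in two space dimensions, \emph{Math. Ann.} \textbf{365} (2016), 969--985.

\bibitem[SWZ24]{SWZ} F. Shao, D. Wei and Z. Zhang, On blow-up for the supercritical defocusing nonlinear wave equation, arXiv:2405.19674.

\bibitem[SS98]{ShS} J. Shatah and M. Struwe, \emph{Geometric wave equations}, Courant Lecture Notes in Mathematics, vol. 2, 1998.

\bibitem[ST10]{ST} J. Sterbenz and D. Tataru, Regularity of wave-maps in dimension $2+1$, \emph{Comm. Math. Phys.} \textbf{298} (2010), 231--264.

\bibitem[Str88]{S88} M. Struwe, Globally regular solutions to the $u^5$ Klein--Gordon equation, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} \textbf{15} (1988), 495--513.

\bibitem[Str11]{S11} M. Struwe, Global well-posedness of the Cauchy problem for a super-critical nonlinear wave equation in two space dimensions, \emph{Math. Ann.} \textbf{350} (2011), 707--719.

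\bibitem[Str13]{S13} M. Struwe, The critical nonlinear wave equation in two space dimensions, \emph{J. Eur. Math. Soc.} \textbf{15} (2013), 1805--1823.

\bibitem[Tao07]{T07} T. Tao, Global regularity for a logarithmically supercritical defocusing nonlinear wave equation for spherically symmetric data, \emph{J. Hyperbolic Differ. Equ.} \textbf{4} (2007), 259--265.

\bibitem[Tao16]{T16} T. Tao, Finite-time blowup for a supercritical defocusing nonlinear wave system, \emph{Anal. PDE} \textbf{9} (2016), 1999--2030.

\bibitem[Tru67]{Tr} N.S. Trudinger, On imbeddings into Orlicz spaces and some applications, \emph{J. Math. Mech.} \textbf{17} (1967), 473--483.

\end{thebibliography}

\end{document}
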